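\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\title[Large-data scattering for the Boltzmann equation]{Large-data scattering for the Boltzmann equation without angular cutoff and related equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\ms}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ml}{\mathcal L}
\newcommand{\mr}{\mathcal R}
\newcommand{\md}{\mathcal D}
\newcommand{\mk}{\mathcal K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\intr}{\int_{\R^d}}
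\newcommand{\intrr}{\int_{\R^d\times\R^d}}

\begin{document}
\allowdisplaybreaks
\keywords{Boltzmann equation, Landau equation, long-range interactions, renormalized solutions, scattering, moment of inertia}

\begin{abstract}
We study the large-time behavior of a finite mass of gas expanding into vacuum. We prove that the renormalized solutions of the Boltzmann equation without angular cutoff in $\R^d$ approach a solution of the free transport equation strongly in $L^1$, provided that the exponent of the collision kernel satisfies $\gamma>1-d$. The initial data need only have finite mass, energy, moment of inertia, and entropy. No smallness, regularity, or symmetry is assumed. We obtain the same result for the Landau equation with moderately soft potentials. For cutoff kernels we prove a logarithmic rate of convergence, which is optimal for hard spheres.
\end{abstract}

\maketitle
\tableofcontents

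%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A gas released into vacuum is subject to two competing effects. Collisions drive it towards local equilibrium, while expansion lowers the density and makes collisions rarer. If expansion wins, the gas should eventually move as if there were no collisions. In this paper we show that this happens for initial data of any size.

Let $f(t,x,v)\geq 0$ be the density of particles with position $x\in\R^d$ and velocity $v\in\R^d$ at time $t$, where $d\geq2$. The Boltzmann equation is
\begin{equation}\label{main_eq}
\pa_t f+v\cdot\nabla_x f=Q(f,f),\qquad f(0,x,v)=f_0(x,v),
\end{equation}
with
\[
Q(f,f)=\int_{\R^d\times\ms^{d-1}}B(v-v_*,\sigma)\,(f'f'_*-ff_*)\,d\sigma dv_*.
\]
Here $f_*$, $f'$, and $f_*'$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
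\]
The kernel has the form $B=|v-v_*|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $\sigma$ and $v-v_*$. For forces of infinite range, $b$ has a nonintegrable singularity at $\theta=0$. We set
\[
f^\sharp(t,x,v):=f(t,x+tv,v),
\]
and we say that $f$ \emph{scatters} if $f^\sharp(t)$ converges strongly in $L^1(\R^d\times\R^d)$ as $t\to\infty$.

Global solutions are known to exist for all data with finite mass, energy, moment of inertia, and entropy. For integrable $b$, the cutoff case, these are the renormalized solutions of DiPerna and Lions \cite{DL,DL2}. Without cutoff, Alexandre and Villani \cite{AV} constructed renormalized solutions with defect measure, using the entropy dissipation estimate of \cite{ADVW}. The corresponding theory for the Landau equation is developed in \cite{Lio,Vil,AV2}. We refer to \cite{Vil2} for a survey.

Earlier work on scattering is perturbative, or assumes pointwise bounds on the solution. For cutoff kernels, global solutions near vacuum were constructed in \cite{IS,Ham}. Their limits along free trajectories were studied by Toscani \cite{Tos}, who showed that the limit need not be Maxwellian, and by Lu \cite{Lu}. Bardos, Gamba, Golse, and Levermore \cite{BGGL} built a scattering theory near global Maxwellians of small mass for cutoff kernels with $\gamma>1-d$. For long-range interactions, Luk \cite{Luk} proved global existence and scattering for the Landau equation with $-2<\gamma<0$ and small, smooth, localized data. Chaturvedi extended this to hard potentials \cite{Cha2} and to the non-cutoff Boltzmann equation with moderately soft potentials \cite{Cha}. For large data, dispersive estimates for macroscopic quantities are available, see Perthame \cite{Per}, but they do not identify an asymptotic state. See also \cite{Lio2} for the large-time behavior of renormalized solutions with cutoff.

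To the best of our knowledge, it has remained open whether large solutions scatter in the presence of long-range interactions. There are three difficulties. No pointwise bound on $f$ or on its density is known. The collision operator is a diffusion of fractional order with rough coefficients, and the renormalized equation is only an inequality. Finally, the compactness in $v$ comes from the collisions, and these are being switched off as $t\to\infty$.

Our main result is that the solutions of \cite{AV} scatter whenever $\gamma>1-d$. The starting point is the idea used by Choi \cite{Choi} to study blow-up for Vlasov/Navier-Stokes equations, which goes back to Sideris \cite{Sid} and Xin \cite{Xin} for fluids. One combines the moment of inertia $I$, the momentum weight $W$, and the energy $E$ into the functional
\[
J=I-tW+t^2E,
\]
whose growth is controlled however strong the interactions are. The conservation of $J$ for \eqref{main_eq} is classical \cite{DL,Per}. In \cite{Choi} the bound on $J$ forces the internal energy to decay. We use it as the energy bound of the gas in an expanding frame, where $t=\infty$ becomes a finite time and the collision operator carries an integrable factor. This reduction is the kinetic counterpart of the argument of Tsutsumi and Yajima \cite{TY} for the nonlinear Schr\"odinger equation.

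The new step is the proof that the limit at this final time is strong. The bound on $J$ shows that the remaining collisions cannot change the distribution above a certain small scale in velocity. The entropy dissipation is finite, so its tail tends to zero, and this makes the distribution flat at a slightly \emph{larger} scale. Velocity averaging transfers the flatness to the space variable, and no scale is left on which oscillations could survive. The combination of entropy dissipation and averaging is the one that gives compactness on finite time intervals in \cite{Lio,AV}. The use of averaging at a vanishing scale to obtain a strong trace is an idea of Vasseur \cite{Vas} for scalar conservation laws.

The paper is organized as follows. Section \ref{sec_pre} contains the a priori estimates, the assumptions on the kernel, and the main results, which are proved in Section \ref{sec_pf}. In Section \ref{sec_ext} we treat the Landau equation and cutoff kernels. We also discuss the range $\gamma\leq1-d$, in which we do not prove scattering. An averaging inequality is proved in the Appendix.

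%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and main results}\label{sec_pre}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^d\times\R^d)$ and $\la\cdot,\cdot\ra$ for the integral of a product over $\R^d\times\R^d$. The ball of radius $R$ about the origin of $\R^d$ is denoted by $B_R$.

\subsection{A priori estimates}
We use the following quantities.\medskip

\noindent$\bullet$ Mass and energy:
\[
m(t):=\intrr f\,dxdv,\qquad E(t):=\frac12\intrr|v|^2f\,dxdv.
\]
$\bullet$ Momentum weight and moment of inertia:
\[
W(t):=\intrr (x\cdot v)f\,dxdv,\qquad I(t):=\frac12\intrr|x|^2f\,dxdv.
\]
$\bullet$ Entropy and entropy dissipation:
\[
H(t):=\intrr f\log f\,dxdv,\qquad \md(t):=\intr D(f(t,x,\cdot))\,dx,
\]
where
\[
D(g):=\frac14\int_{\R^d\times\R^d\times\ms^{d-1}}B\,(g'g'_*-gg_*)\log\frac{g'g_*'}{gg_*}\,d\sigma dv_*dv\in[0,\infty].
\]
We also set
\[
J(t):=I(t)-tW(t)+t^2E(t)=\frac12\intrr|x-tv|^2f\,dxdv .
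\]
Throughout the paper $f_0\geq0$ and
\begin{equation}\label{ini}
\mathcal E_0:=\intrr f_0\left(1+|x|^2+|v|^2+|\log f_0|\right)dxdv<\infty .
\end{equation}

Collisions conserve mass, momentum, and energy at each point $x$. Hence a smooth, rapidly decaying solution satisfies $m'=E'=0$, $I'=W$, and $W'=2E$, so that $J'=0$. The $H$-theorem gives $H'=-\md$. For weak solutions these identities take the form
\begin{equation}\label{apriori}
m(t)=m(0),\quad E(t)\leq E(0),\quad J(t)\leq J(0),\quad H(t)+\int_0^t\md(t')\,dt'\leq H(0)\qquad(t\geq0).
\end{equation}
Although $I$ grows quadratically, the bound on $J$ gives estimates which are uniform in time.

\begin{lemma}\label{lem_unif}
If $f\geq0$ satisfies \eqref{ini} and \eqref{apriori}, then there is $C_0=C_0(d,\mathcal E_0)$ such that
\[
\sup_{t\geq0}\intrr f\left(1+|x-tv|^2+|v|^2+|\log f|\right)dxdv+\int_0^\infty\md(t)\,dt\leq C_0 .
\]
\end{lemma}
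\begin{proof}
We have $-z\log z\leq zq+e^{-q}$ for $z,q\geq0$. Taking $q=|x-tv|^2+|v|^2$, we find
\[
\int_{\{f\leq1\}}f|\log f|\,dxdv\leq 2J(0)+2E(0)+\pi^d .
\]
The claim now follows from the last inequality in \eqref{apriori}.
\end{proof}

\subsection{Main results}
We make the following assumptions on the collision kernel.
\begin{itemize}
\item[{\bf (H1)}] $B(z,\sigma)=|z|^\gamma b(\cos\theta)$, and $b$ vanishes for $\theta>\pi/2$.
\item[{\bf (H2)}] There are $s\in(0,1)$ and $c_b>0$ such that
\[
c_b\,\theta^{-1-2s}\leq \sin^{d-2}\theta\; b(\cos\theta)\leq c_b^{-1}\theta^{-1-2s}\qquad\mbox{for }0<\theta\leq\pi/2 .
\]
\item[{\bf (H3)}] $\gamma+2s<2$ and $\kappa:=d+\gamma-1>0$.
\end{itemize}
The restriction on the support in {\bf (H1)} is the usual symmetrization in $\sigma\mapsto-\sigma$. The condition $\gamma+2s<2$ is that of the existence theory in \cite{AV}. In dimension three, a repulsive force $r^{-q}$ gives $\gamma=(q-5)/(q-1)$ and $s=1/(q-1)$, so the assumptions hold exactly when $q>7/3$. This includes all hard, Maxwellian, and moderately soft inverse power laws.

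We next recall the renormalized formulation of \cite{AV}. We call $\beta\in C^2([0,\infty))$ \emph{admissible} if it is bounded, $\beta(0)=0$, $0<\beta'(z)\leq C/(1+z)$, and $\beta''<0$. The main example is
\[
\beta_K(z):=\frac{Kz}{K+z},\qquad K\geq2 .
\]
By concavity, $0\leq z\beta'(z)\leq\beta(z)$, and
\begin{equation}\label{concave}
\beta'(f)(f'f_*'-ff_*)\geq\left[f_*'\beta(f')-f_*\beta(f)\right]+\left(f\beta'(f)-\beta(f)\right)(f_*'-f_*).
\end{equation}
The cancellation lemma of \cite{ADVW} states that
\[
\int_{\R^d\times\ms^{d-1}} B\,(f_*'-f_*)\,d\sigma dv_*=c_B\intr|v-v_*|^\gamma f_*\,dv_*
\]
with a finite constant $c_B>0$. For functions $g$ and $\varphi$ of the velocity, we therefore define
\begin{equation}\label{def_R}
\mr_\beta(g,\varphi):=\intrr g_*\Big[\beta(g)\,\ml\varphi+c_B|v-v_*|^\gamma\big(g\beta'(g)-\beta(g)\big)\varphi\Big]dvdv_*,
\end{equation}
where
\[
\ml\varphi(v,v_*):=\lim_{\theta_0\to0}\int_{\{\theta\geq\theta_0\}}B(v-v_*,\sigma)\left(\varphi(v')-\varphi(v)\right)d\sigma .
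\]
The integral \eqref{def_R} converges absolutely, see Lemma \ref{lem_upper}.

\begin{definition}\label{def_sol}
We write $f\in\mathfrak S_0$ if $f$ is nonnegative and measurable, $t\mapsto f(t)$ is continuous on $[0,\infty)$ in the sense of distributions, $f(0)=f_0$, the relations \eqref{apriori} hold, and
\begin{equation}\label{renorm}
-\int_0^\infty\!\!\intrr\beta(f)(\pa_t+v\cdot\nabla_x)\varphi\,dxdvdt\geq\int_0^\infty\!\!\intr\mr_\beta(f,\varphi)\,dxdt
\end{equation}
for every admissible $\beta$ and every $0\leq\varphi\in C_c^\infty((0,\infty)\times\R^d\times\R^d)$.
\end{definition}

\begin{remark}\label{rmk_exist}
For every $f_0$ satisfying \eqref{ini}, the solutions constructed in \cite{AV} belong to $\mathfrak S_0$. Indeed, \eqref{renorm} is their renormalized inequality with the nonnegative remainder in \eqref{concave} dropped. These solutions conserve mass, and they are strong limits of DiPerna-Lions solutions for truncated kernels. The latter satisfy \eqref{apriori} by \cite{DL,DL2}, and the inequalities pass to the limit by lower semicontinuity. Smooth global solutions with enough decay also belong to $\mathfrak S_0$.
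\end{remark}

Our main results are the following.

\begin{theorem}\label{main_thm}
Let $d\geq2$, assume {\bf (H1)}-{\bf (H3)}, and let $f_0$ satisfy \eqref{ini}. Then every $f\in\mathfrak S_0$ scatters. More precisely, there is $0\leq f_\infty\in L^1(\R^d\times\R^d)$, with the same mass as $f_0$, such that for every $0\leq p<2$
\[
\lim_{t\to\infty}\intrr(1+|x|+|v|)^p\,\big|f(t,x+tv,v)-f_\infty(x,v)\big|\,dxdv=0 .
\]
\end{theorem}

As a consequence, the macroscopic flow is asymptotically self-similar.

\begin{corollary}\label{main_coro}
In the setting of Theorem \ref{main_thm}, let $\rho:=\intr f\,dv$ and $j:=\intr vf\,dv$. Then, as $t\to\infty$,
\[
t^d\rho(t,ty)\to\intr f_\infty(x,y)\,dx,\qquad t^{d+1}\big(j(t,ty)-y\rho(t,ty)\big)\to-\intr xf_\infty(x,y)\,dx
\]
strongly in $L^1(\R^d_y)$.
\end{corollary}

\begin{remark}
Uniqueness in $\mathfrak S_0$ is not needed. The theorem applies to each solution separately, and $f_\infty$ may depend on the solution.
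\end{remark}

The proof uses one result from the literature, the coercivity estimate of Alexandre, Desvillettes, Villani, and Wennberg. For $A\geq1$, let
\[
\mk_A:=\left\{g\geq0:\ \intr g\,dv\geq\frac1A,\quad\intr g\left(1+|v|^2+|\log g|\right)dv\leq A\right\}.
\]

\begin{lemma}[{\cite[Theorem 1]{ADVW}}]\label{lem_advw}
Assume {\bf (H1)} and {\bf (H2)}. For all $A,R\geq1$ there is $C>0$ such that
\[
\|\sqrt g\|_{H^s(B_R)}^2\leq C\left(1+D(g)\right)\qquad\mbox{for all }g\in\mk_A .
\]
\end{lemma}

No restriction on $\gamma$ is needed here. Since $D$ is monotone in $B$, one may first replace $|z|^\gamma$ by a smaller smooth function which decays at infinity and is positive away from the origin.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Scattering of renormalized solutions}\label{sec_pf}

In this section we prove Theorem \ref{main_thm} and Corollary \ref{main_coro}. We first pass to the frame in which $J$ is the kinetic energy. For $t\geq1$, set
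\begin{equation}\label{frame}
\tau:=-\frac1t\in[-1,0),\qquad y:=\frac xt,\qquad w:=tv-x,\qquad F(\tau,y,w):=f(t,x,v).
\end{equation}
When $\mr_\beta$ and $D$ are applied to $F$, they act in the variable $w$. We write
\[
\md_F(\tau):=\intr D(F(\tau,y,\cdot))\,dy .
\]

\begin{lemma}\label{lem_frame}
There is $C_1=C_1(d,\mathcal E_0)$ such that
\begin{equation}\label{F_bd}
\sup_{-1\leq\tau<0}\intrr F\left(1+|y|^2+|w|^2+|\log F|\right)dydw+\int_{-1}^0|\tau|^{\kappa-1}\md_F(\tau)\,d\tau\leq C_1 .
\end{equation}
Moreover, for admissible $\beta$ and $0\leq\Phi\in C_c^\infty((-1,0)\times\R^d\times\R^d)$,
\begin{equation}\label{F_eq}
-\int_{-1}^0\la\beta(F),(\pa_\tau+w\cdot\nabla_y)\Phi\ra\,d\tau\geq\int_{-1}^0|\tau|^{\kappa-1}\intr\mr_\beta(F,\Phi)\,dyd\tau .
\end{equation}
\end{lemma}
\begin{proof}
We have
\[
dxdv=dydw,\qquad dt=t^2d\tau,\qquad\pa_t+v\cdot\nabla_x=t^{-2}(\pa_\tau+w\cdot\nabla_y).
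\]
For fixed $(t,x)$, the map $v\mapsto w$ is a dilation followed by a translation, so it commutes with the collision rule. In addition,
\[
|v-v_*|^\gamma\,dxdvdv_*=t^{-d-\gamma}|w-w_*|^\gamma\,dydwdw_*,\qquad t^{-d-\gamma}dt=|\tau|^{\kappa-1}d\tau .
\]
Thus \eqref{renorm} becomes \eqref{F_eq}, and $\md(t)\,dt=|\tau|^{\kappa-1}\md_F(\tau)\,d\tau$. Since $y=v+\tau w$, the bound \eqref{F_bd} follows from Lemma \ref{lem_unif}.
\end{proof}

We have to show that $F(\tau)$ converges in $L^1$ as $\tau\uparrow0$. The next lemma bounds the collision term on test functions which vary on a velocity scale $\ell\in(0,1]$. Set
\[
[\varphi]_\ell:=\|\varphi\|_{L^\infty}+\ell^2\|\nabla_w^2\varphi\|_{L^\infty},
\]
and note that $\ell\|\nabla_w\varphi\|_{L^\infty}\leq C[\varphi]_\ell$ by Taylor's formula. The bound is linear in $g$, which will allow us to integrate it in $y$ using only the mass and $J$.

\begin{lemma}\label{lem_upper}
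Let $\beta$ be admissible and $R\geq1$. There is $C>0$ such that for all $g\geq0$, $\varphi\in C_c^2(B_R)$, and $0<\ell\leq1$,
\[
|\mr_\beta(g,\varphi)|\leq C\ell^{-2s}[\varphi]_\ell\intr g\,(1+|w|^2)\,dw .
\]
\end{lemma}
\begin{proof}
Write $z=w-w_*$. Since $\gamma>-d$ and $\gamma+2s<2$,
\begin{equation}\label{ball}
\int_{B_{2R}}|z|^\gamma(1+|z|)^{2s}\,dw\leq C(1+|w_*|^2).
\end{equation}
Together with $|g\beta'(g)-\beta(g)|\leq\sup\beta$, this bounds the second term in \eqref{def_R}. For the first term it suffices to prove that
\begin{equation}\label{L_bd}
\intr|\ml\varphi(w,w_*)|\,dw\leq C\ell^{-2s}[\varphi]_\ell\,(1+|w_*|^2).
\end{equation}

We have $|w'-w|=|z|\sin(\theta/2)$, and the mean of $w'-w$ over the directions $\sigma$ with a given $\theta$ is $-z\sin^2(\theta/2)$. By Taylor's formula, the corresponding mean of $\varphi(w')-\varphi(w)$ is at most
\[
C[\varphi]_\ell\min\left\{1,\theta^2(1+|z|/\ell)^2\right\}
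\]
in absolute value. Integrating in $\theta$ and using {\bf (H2)}, we get
\[
|\ml\varphi|\leq C[\varphi]_\ell\,|z|^\gamma(1+|z|/\ell)^{2s}\leq C\ell^{-2s}[\varphi]_\ell\,|z|^\gamma(1+|z|)^{2s}.
\]
By \eqref{ball}, this controls the part of \eqref{L_bd} where $|w|\leq2R$.

For $|w|>2R$ we have $\varphi(w)=0$, and only collisions with $|w'|\leq R$ contribute. These satisfy
\[
R\leq|w-w'|=|w'-w_*|\tan(\theta/2)\leq(R+|w_*|)\,\theta,
\]
so that $\theta\geq\theta_*:=(1+|w_*|)^{-1}$. For fixed $\theta$, the vector $w'-w_*$ is obtained from $z$ by a rotation through the angle $\theta/2$, in a uniformly distributed direction, and a dilation by $\cos(\theta/2)$. Polar coordinates about $w_*$ therefore give
\begin{align*}
\int_{|w|>2R}|\ml\varphi|\,dw&\leq\|\varphi\|_{L^\infty}\intr\int_{\{\theta\geq\theta_*\}}B\,\mathbf 1_{B_R}(w')\,d\sigma dw\\
&=\|\varphi\|_{L^\infty}|\ms^{d-2}|\int_{\theta_*}^{\pi/2}\frac{\sin^{d-2}\theta\;b(\cos\theta)}{\cos^{d+\gamma}(\theta/2)}\,d\theta\int_{B_R}|w'-w_*|^\gamma\,dw'\\
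&\leq C\|\varphi\|_{L^\infty}(1+|w_*|)^{2s+\gamma}.
\end{align*}
This proves \eqref{L_bd}.
\end{proof}

We now fix an admissible $\beta$, a radius $R\geq1$, and $\chi\in C_c^\infty(B_R)$ with $0\leq\chi\leq1$, and we study
\[
u(\tau,y,w):=\chi(w)\,\beta(F(\tau,y,w)).
\]
This function is bounded in $L^1\cap L^\infty$ uniformly in $\tau$. Until Step 4 of the proof of Theorem \ref{main_thm}, constants may depend on $\beta$, $\chi$, $R$, the kernel, and $C_1$.

Let $\Sigma\subset(-1,0)$ be the set of Lebesgue points of $\tau\mapsto F(\tau)\in L^1$. It has full measure, and its points are also Lebesgue points of $u$, because $\beta$ is Lipschitz. We denote the free flow by
\[
U(h)\varphi(y,w):=\varphi(y-hw,w),
\]
and the space of smooth functions on $\R^d\times\R^d$ which are bounded together with all their derivatives by $C_b^\infty$.

\begin{lemma}\label{lem_free}
There is $C_2>0$ such that, for every $0<\ell\leq1$, the function
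\[
\Theta_\ell(\tau):=\|u(\tau)\|_1-C_2\,\ell^{-2s}|\tau|^\kappa
\]
is nondecreasing on $\Sigma$. Moreover, if $\tau_1<\tau_2$ belong to $\Sigma$, $\varphi\in C_b^\infty$, and $\varphi_\tau:=U(\tau)\varphi$, then
\begin{equation}\label{two_sided}
\big|\la u(\tau_2),\varphi_{\tau_2}\ra-\la u(\tau_1),\varphi_{\tau_1}\ra\big|\leq\big(\Theta_\ell(\tau_2)-\Theta_\ell(\tau_1)\big)\sup_{\tau_1\leq\tau\leq\tau_2}[\varphi_\tau]_\ell .
\end{equation}
\end{lemma}
\begin{proof}
Let $N$ be the supremum in \eqref{two_sided}. The functions $\Phi^\pm:=\chi(w)(N\pm\varphi_\tau)$ are nonnegative and solve $(\pa_\tau+w\cdot\nabla_y)\Phi^\pm=0$. They satisfy $[\Phi^\pm]_\ell\leq CN$ for $\tau_1\leq\tau\leq\tau_2$.

We insert $\vartheta(\tau)\psi(y/n)\Phi^\pm$ into \eqref{F_eq}, where $\vartheta\in C_c^\infty(\tau_1,\tau_2)$ and $\psi\in C_c^\infty(\R^d)$ take values in $[0,1]$, and $\psi=1$ near the origin. The term containing $\nabla\psi$ is $O(1/n)$. The collision term is estimated by Lemma \ref{lem_upper} and \eqref{F_bd}. Letting $n\to\infty$, and then letting $\vartheta$ tend to the indicator function of $(\tau_1,\tau_2)$, we obtain
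\[
\la u(\tau_2),N\pm\varphi_{\tau_2}\ra-\la u(\tau_1),N\pm\varphi_{\tau_1}\ra\geq-C_2N\ell^{-2s}\left(|\tau_1|^\kappa-|\tau_2|^\kappa\right).
\]
These two inequalities are \eqref{two_sided}. The choice $\varphi=1$ shows that $\Theta_\ell$ is nondecreasing.
\end{proof}

Next we show that Lemma \ref{lem_advw} applies, with uniform constants, to most of the mass.

\begin{lemma}\label{lem_good}
For every $\e>0$ there are $r,A\geq1$ such that the sets
\[
Y(\tau):=\{y\in B_r:\ F(\tau,y,\cdot)\in\mk_A\}
\]
satisfy $\int_{\R^d\setminus Y(\tau)}\intr F\,dwdy\leq\e$ for all $\tau\in[-1,0)$.
\end{lemma}
\begin{proof}
The region $|y|\geq r$ carries mass at most $C_1r^{-2}$. The points of $B_r$ where $\intr F\,dw<1/A$ carry mass at most $|B_r|/A$. The set $Z$ of points $y$ at which the upper bound in the definition of $\mk_A$ fails has measure at most $C_1/A$. Hence, for any $K\geq2$,
\[
\int_Z\intr F\,dwdy\leq\frac{C_1K|B_K|}{A}+\frac{C_1}{K^2}+\frac{C_1}{\log K}.
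\]
Here the last two terms bound the contributions of $\{|w|>K\}$ and $\{F>K\}$. We choose first $r$ and $K$, and then $A$, sufficiently large.
\end{proof}

Fix an even function $0\leq\phi\in C_c^\infty(B_1)$ with integral one, and let $M_\ell$ be the convolution in $w$ with $\phi_\ell:=\ell^{-d}\phi(\cdot/\ell)$.

\begin{lemma}\label{lem_flat}
For every $\e>0$ there is $C_\e>0$ such that, for $0<\ell\leq1$ and $-1\leq\tau<0$,
\[
\|u(\tau)-M_\ell u(\tau)\|_1\leq\e+C_\e\,\ell^s\left(1+\md_F(\tau)\right)^{1/2}.
\]
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem_good} with $\e/(2\beta'(0))$ in place of $\e$. Since $u\leq\beta'(0)F$, the points $y\notin Y(\tau)$ contribute at most $\e$.

Let $y\in Y(\tau)$ and $g:=F(\tau,y,\cdot)$. The function $\sqrt z\,\beta'(z)$ is bounded, so $|\beta(z_1)-\beta(z_2)|\leq C|\sqrt{z_1}-\sqrt{z_2}|$. Using also $\phi_\ell(h)\leq C\ell^{2s}|h|^{-d-2s}$ and Lemma \ref{lem_advw}, we find
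\begin{align*}
\intr|u-M_\ell u|\,dw&\leq C\ell+C\left(\int_{B_R}\int_{B_\ell}\phi_\ell(h)\,\big|\sqrt g(w)-\sqrt g(w-h)\big|^2\,dhdw\right)^{1/2}\\
&\leq C\ell+C\ell^s\|\sqrt g\|_{H^s(B_{R+1})}\leq C_\e\,\ell^s\left(1+D(g)\right)^{1/2}.
\end{align*}
We integrate over $Y(\tau)\subset B_r$ and use the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{main_thm}}
In Steps 1--3, all limits $\tau\uparrow0$ are taken along $\Sigma$.\medskip

\noindent$\bullet$ {\it Step 1: weak convergence of $u$ and convergence of its norm.} The function $\Theta_1$ is bounded and nondecreasing. Hence it has a limit as $\tau\uparrow0$, and so does $\|u(\tau)\|_1$. For $\varphi\in C_c^\infty$, the estimate \eqref{two_sided} with $\ell=1$ then shows that $\la u(\tau),U(\tau)\varphi\ra$ converges. Since $U(\tau)\varphi\to\varphi$ in $L^2$ and $u(\tau)$ is bounded in $L^2$, there is $u_\infty$ such that
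\[
u(\tau)\rightharpoonup u_\infty\quad\mbox{weakly in }L^2 .
\]
The function $\tilde\beta:=\beta-\beta^2/(4\sup\beta)$ is also admissible. Applying the convergence of the $L^1$ norm to the pairs $(\chi^2,\beta)$ and $(\chi^2,\tilde\beta)$ and subtracting, we see that
\[
L:=\lim_{\tau\uparrow0}\|u(\tau)\|_2
\]
exists. Strong convergence in $L^2$ will follow once we show that $L\leq\|u_\infty\|_2$.\medskip

\noindent$\bullet$ {\it Step 2: choice of the velocity scale.} For $0<T<1/3$, define
\[
e(T):=\int_{-2T}^0|\tau|^{\kappa-1}\left(1+\md_F(\tau)\right)d\tau,\qquad \ell^{2s}:=\frac{T^\kappa}{\sqrt{e(T)}} .
\]
By \eqref{F_bd} and $\kappa>0$, we have $e(T)\to0$ as $T\to0$. Since $e(T)\geq T^\kappa/\kappa$, we also have $\ell\to0$. This scale has two properties.

First, $\ell^{-2s}T^\kappa=\sqrt{e(T)}\to0$. Together with Step 1, this gives
\begin{equation}\label{osc}
\eta(T):=\sup_{\tau_1,\tau_2\in\Sigma\cap[-3T,0)}|\Theta_\ell(\tau_2)-\Theta_\ell(\tau_1)|\to0\qquad\mbox{as }T\to0 .
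\end{equation}
Second, the mean of $1+\md_F$ over $[-2T,-T]$ is at most $CT^{-\kappa}e(T)$. By Lemma \ref{lem_flat}, the mean of $\|u-M_\ell u\|_1$ over this interval is then at most $\e+C_\e\,e(T)^{1/4}$. Since $\e$ is arbitrary and $u$ is bounded,
\begin{equation}\label{flat_w}
\frac1T\int_{-2T}^{-T}|\la u,u-M_\ell u\ra|\,d\tau\to0\qquad\mbox{as }T\to0 .
\end{equation}
From now on $T$ is so small that $\ell\leq1$ and $\eta(T)\leq1$.\medskip

\noindent$\bullet$ {\it Step 3: strong convergence of $u$.} Fix a radial function $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$. For $\lambda\geq1$, let $S_\lambda$ be the Fourier multiplier in $y$ with symbol $\zeta(\ell T\xi/\lambda)$. For $\psi\in L^\infty$ we have
\[
\|\nabla_y^i\nabla_w^kS_\lambda M_\ell\psi\|_\infty\leq C_{i,k}\left(\frac{\lambda}{\ell T}\right)^i\ell^{-k}\|\psi\|_\infty .
\]
Since $\nabla_wU(h)=U(h)(\nabla_w-h\nabla_y)$, it follows that
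\begin{equation}\label{test_bd}
[U(h)S_\lambda M_\ell\psi]_\ell\leq C\left(1+\frac{|h|\lambda}{T}\right)^2\|\psi\|_\infty .
\end{equation}

Let $\Lambda\geq1$. By \eqref{two_sided} and $\eta(T)\leq1$, the averaging inequality of Lemma \ref{lem_avg} applies and gives
\begin{equation}\label{flat_y}
\frac1T\int_{-2T}^{-T}|\la u,M_\ell u-S_\Lambda M_\ell u\ra|\,d\tau\leq C\Lambda^{-1/8},
\end{equation}
with $C$ independent of $T$ and $\Lambda$.

Now fix $\tau\in\Sigma\cap[-2T,-T]$ and put $\varphi:=S_\Lambda M_\ell u(\tau)$. We use the free evolution of $\varphi$ as a test function for all later times. By \eqref{test_bd}, $[U(h)\varphi]_\ell\leq C\Lambda^2$ for $0\leq h\leq2T$. Thus \eqref{two_sided} yields
\[
\la u(\tau),\varphi\ra\leq\la u(\tau_2),U(\tau_2-\tau)\varphi\ra+C\Lambda^2\eta(T)\qquad\mbox{for }\tau_2\in\Sigma\cap(\tau,0).
\]
As $\tau_2\uparrow0$, the first term on the right tends to $\la u_\infty,U(-\tau)\varphi\ra$. The operators $U$, $S_\Lambda$, and $M_\ell$ have norm at most one on $L^2$, so
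\begin{equation}\label{forward}
\la u(\tau),S_\Lambda M_\ell u(\tau)\ra\leq\|u_\infty\|_2\|u(\tau)\|_2+C\Lambda^2\eta(T).
\end{equation}
We write
\[
\|u\|_2^2=\la u,u-M_\ell u\ra+\la u,M_\ell u-S_\Lambda M_\ell u\ra+\la u,S_\Lambda M_\ell u\ra,
\]
average over $[-2T,-T]$, and let $T\to0$ with $\Lambda$ fixed. By \eqref{osc}, \eqref{flat_w}, \eqref{flat_y}, and \eqref{forward},
\[
L^2\leq C\Lambda^{-1/8}+\|u_\infty\|_2\,L .
\]
Letting $\Lambda\to\infty$, we get $L\leq\|u_\infty\|_2$. Hence $u(\tau)\to u_\infty$ strongly in $L^2$. The second moments of $u$ are bounded by \eqref{F_bd}, so the convergence also holds in $L^1$.\medskip

\noindent$\bullet$ {\it Step 4: removal of the truncation.} Take $\beta=\beta_K$, and choose $\chi$ equal to one on $B_K$. We have $F-\beta_K(F)=F^2/(K+F)$, which is at most $F/\sqrt K$ where $F\leq\sqrt K$. Therefore
\begin{equation}\label{trunc}
\|F-\beta_K(F)\|_1\leq\frac{C_1}{\sqrt K}+\frac{2C_1}{\log K},\qquad\|(1-\chi)\beta_K(F)\|_1\leq\frac{C_1}{K^2},
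\end{equation}
uniformly in $\tau$. Since $K$ is arbitrary, Step 3 shows that $F(\tau)$ converges in $L^1$ to some $F_\infty$ as $\tau\uparrow0$ along $\Sigma$. The set $\Sigma$ is dense, $F$ is continuous in time in the sense of distributions, and the $L^1$ norm is lower semicontinuous for this convergence. Hence
\begin{equation}\label{F_conv}
\lim_{\tau\uparrow0}\|F(\tau)-F_\infty\|_1=0
\end{equation}
without restriction on $\tau$.

By \eqref{frame}, $f^\sharp(t,x,v)=F(\tau,v-\tau x,-x)$. Set $f_\infty(x,v):=F_\infty(v,-x)$. Then
\[
\|f^\sharp(t)-f_\infty\|_1\leq\|F(\tau)-F_\infty\|_1+\|U(-\tau)F_\infty-F_\infty\|_1\to0 .
\]
In particular $f_\infty$ has mass $m(0)$. The second moments of $f^\sharp(t)$ are bounded by Lemma \ref{lem_unif}, and those of $f_\infty$ by Fatou's lemma. H\"older's inequality now gives the weighted convergence for $p<2$.\qed

\subsection{Proof of Corollary \ref{main_coro}}
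By \eqref{frame},
\[
t^d\rho(t,ty)=\intr F(\tau,y,w)\,dw,\qquad t^{d+1}\big(j(t,ty)-y\rho(t,ty)\big)=\intr wF(\tau,y,w)\,dw .
\]
It follows from \eqref{F_conv} and \eqref{F_bd} that $(1+|w|)F(\tau)\to(1+|w|)F_\infty$ in $L^1$. Since $F_\infty(y,w)=f_\infty(-w,y)$, both limits follow.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further extensions}\label{sec_ext}

Apart from the a priori bounds, the proof of Theorem \ref{main_thm} uses three properties of the collision operator: its homogeneity, the upper bound of Lemma \ref{lem_upper}, and the lower bound of Lemma \ref{lem_advw}. The two bounds must have the same order $s$. We first verify these properties for the Landau equation. We then consider cutoff kernels and very soft potentials.

\subsection{The Landau equation}\label{sec_landau}
Let $d=3$ and $-3\leq\gamma\leq0$. The Landau equation is \eqref{main_eq} with
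\[
Q(f,f)=\nabla_v\cdot\int_{\R^3}a(v-v_*)\left(f_*\nabla_vf-f\nabla_{v_*}f_*\right)dv_*,\qquad a(z)=|z|^{\gamma}\left(|z|^2\,\mathbb I-z\otimes z\right).
\]
With $z=v-v_*$, its entropy dissipation is
\begin{equation}\label{D_L}
D(g):=2\int_{\R^3\times\R^3}|z|^\gamma\,\big|z\times(\nabla_v-\nabla_{v_*})\sqrt{gg_*}\big|^2\,dvdv_* .
\end{equation}
The derivatives are taken in the sense of distributions, and $D(g)=\infty$ if the cross product is not a function.

For $\gamma>-3$, we multiply the equation by $\beta'(f)$ and drop the nonnegative term $-\beta''(f)(a*f)\nabla_vf\cdot\nabla_vf$. This gives \eqref{renorm}, where now
\begin{equation}\label{L_L}
\ml\varphi:=a(z):\nabla^2\varphi(v)-4|z|^\gamma z\cdot\nabla\varphi(v),\qquad c_B:=2(\gamma+3)
\end{equation}
in \eqref{def_R}. This inequality is satisfied by the renormalized solutions with defect measure of \cite{Vil,AV2}.

\begin{definition}
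We write $f\in\mathfrak S_1$ if $f$ satisfies Definition \ref{def_sol} with $D$, $\ml$, and $c_B$ given by \eqref{D_L} and \eqref{L_L}.
\end{definition}

The following lemma is a local version of an estimate of Desvillettes \cite{Des}. We include a proof along the same lines.

\begin{lemma}\label{lem_des}
Let $-3\leq\gamma\leq0$. For all $A,R\geq1$ there is $C>0$ such that
\[
\|\sqrt g\|^2_{H^1(B_R)}\leq C(1+D(g))\qquad\mbox{for all }g\in\mk_A .
\]
\end{lemma}
\begin{proof}
Assume $D(g)<\infty$, and set $p:=\sqrt g$ and $q:=z\times(\nabla_v-\nabla_{v_*})(pp_*)$. The class $\mk_A$ is tight and uniformly integrable, with mass bounded below. Hence there are $r,c>0$, depending only on $A$, such that $|\{v\in B_r:p\geq c\}|\geq c$.

Fix $0\leq\psi\in C_c^\infty(B_{2r})$ with $\psi=1$ on $B_r$. A subset of $B_r$ of measure $c$ cannot concentrate near a plane. The Gram matrix of $1,v_1,v_2,v_3$ in $L^2(p\psi\,dv)$ is therefore bounded below in terms of $A$. Thus, for each vector $\mathbf e_i$ of the standard basis, there is a function $h_i$, equal to $\psi$ times an affine function, such that
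\[
\int_{\R^3}ph_i\,dv=0,\qquad\int_{\R^3}ph_i\,v\,dv=-\mathbf e_i,\qquad\|h_i\|_{C^1}\leq C(A).
\]
Testing $q$ with $h_i(v_*)$ and integrating by parts in $v_*$, we obtain
\[
\mathbf e_i\times\nabla p(v)=\int_{\R^3}q\,h_i(v_*)\,dv_*-p(v)\int_{\R^3}p_*\,z\times\nabla h_i(v_*)\,dv_*
\]
in the sense of distributions. Since $\gamma\leq0$, we have $\|q\|^2_{L^2(B_R\times B_{2r})}\leq CD(g)$. The right-hand side is therefore bounded in $L^2(B_R)$ by $C(1+D(g))^{1/2}$. We conclude by summing over $i$.
\end{proof}

\begin{theorem}\label{thm_landau}
Let $d=3$ and $-2<\gamma\leq0$, and let $f_0$ satisfy \eqref{ini}. Then the conclusions of Theorem \ref{main_thm} and Corollary \ref{main_coro} hold for every $f\in\mathfrak S_1$.
\end{theorem}
\begin{proof}
We follow Section \ref{sec_pf} with $s=1$ and $\kappa=\gamma+2>0$. The expressions \eqref{D_L} and \eqref{L_L} are translation invariant and have the same homogeneity as before, so Lemma \ref{lem_frame} holds. If $\varphi\in C_c^2(B_R)$, then
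\[
|\ml\varphi|\leq C\ell^{-2}[\varphi]_\ell\left(|z|^{\gamma+2}+|z|^{\gamma+1}\right)\mathbf 1_{B_R}(w).
\]
As $-2<\gamma\leq0$, this gives \eqref{L_bd} with $s=1$, and hence Lemmas \ref{lem_upper} and \ref{lem_free}. Lemma \ref{lem_good} is unchanged. Lemma \ref{lem_flat} follows from Lemma \ref{lem_des} and the inequality
\[
\|\sqrt g-\sqrt g(\cdot-h)\|_{L^2(B_R)}\leq|h|\,\|\nabla\sqrt g\|_{L^2(B_{R+1})},\qquad|h|\leq1 .
\]
The rest of Section \ref{sec_pf} uses the collision operator only through these lemmas.
\end{proof}

\subsection{Cutoff kernels}
Let $B=|z|^\gamma b(\cos\theta)$ with $0\leq b\in L^1(\ms^{d-1})$ and $1-d<\gamma\leq1$. The loss term of $Q(f,f)$ is then $\nu f$, where
\[
\nu(t,x,v):=\|b\|_{L^1(\ms^{d-1})}\intr|v-v_*|^\gamma f_*\,dv_* .
\]
It contains no derivatives, so Steps 1--3 above are not needed. The argument is so short that the existence of the limit in this case may be known to specialists. We include it because it gives a rate.

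\begin{definition}
We write $f\in\mathfrak S_2$ if $f\in C([0,\infty);L^1)$ is a renormalized solution of \eqref{main_eq} in the sense of \cite{DL} which satisfies \eqref{apriori}.
\end{definition}

\begin{theorem}\label{thm_cutoff}
Let $f_0$ satisfy \eqref{ini}. Then every $f\in\mathfrak S_2$ scatters, and
\[
\|f^\sharp(t)-f_\infty\|_1\leq\frac{C}{\log(2+t)}\qquad\mbox{for all }t\geq0,
\]
where $C$ depends only on $d$, $B$, and an upper bound for $\mathcal E_0$. For hard spheres, no bound of this kind holds with a function that is $o(1/\log t)$.
\end{theorem}
\begin{proof}
Since the gain term is nonnegative and $f\beta_K'(f)\leq K$, the renormalized equation gives $\pa_t\beta_K(f^\sharp)\geq-K\nu^\sharp$. Thus, for $t\geq T\geq1$,
\begin{equation}\label{mono}
f^\sharp(t)\geq\beta_K(f^\sharp(t))\geq\beta_K(f^\sharp(T))-K\int_T^t\nu^\sharp(t')\,dt'\qquad\mbox{a.e.}
\end{equation}
In the variables \eqref{frame}, the bounds on the mass and on $J$ give
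\[
\int_{B_K\times\R^d}\nu^\sharp(t)\,dxdv=Ct^{-d-\gamma}\intrr F(\tau,y,w_*)\int_{B_K}|w-w_*|^\gamma\,dw\,dydw_*\leq C\left(\frac Kt\right)^{d+\gamma}.
\]
We use conservation of mass, then \eqref{mono} for $|x|<K$, the bound on $J$ for $|x|\geq K$, and \eqref{trunc}. This yields
\[
\|f^\sharp(t)-f^\sharp(T)\|_1=2\big\|(f^\sharp(T)-f^\sharp(t))_+\big\|_1\leq C\left(\frac1{\log K}+K^{\kappa+2}\,T^{-\kappa}\right).
\]
For large $T$ we choose $K^{\kappa+2}=T^{\kappa/2}$. This proves the convergence and the rate. For bounded $T$ the estimate follows from the bound on the mass.

For hard spheres, $\gamma=1$. Let $g\in\mathfrak S_2$ be a solution whose initial datum is the indicator function of $B_1\times B_1$; it exists by \cite{DL,DL2}. There is $t_1>0$ with $g^\sharp(t_1)\neq g_\infty$. Otherwise $g^\sharp$ would be constant in time, and \eqref{apriori} would give $\md=0$. Then $g(t,x,\cdot)$ would be Maxwellian or zero almost everywhere, which is impossible for a nonzero function with bounded velocities.

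For $T\geq3$, define $a$ by $a^{d-1}=1/\log T$, and set
\[
f(t,x,v):=T^da^{-d-1}\,g\left(\frac tT,\frac xa,\frac{Tv}a\right).
\]
This scaling preserves the equation and the class $\mathfrak S_2$, and it multiplies $L^1$ norms by $a^{d-1}$. Since $0\leq\log(T^da^{-d-1})\leq C\log T$, the quantity $\mathcal E_0$ of $f$ is bounded independently of $T$. On the other hand,
\[
\|f^\sharp(t_1T)-f_\infty\|_1=\frac{\|g^\sharp(t_1)-g_\infty\|_1}{\log T}.
\]
This proves the last assertion.
\end{proof}

\subsection{Very soft potentials}
If $\gamma\leq1-d$, the factor $|\tau|^{\kappa-1}$ in \eqref{F_eq} is not integrable, and we do not know whether $f^\sharp$ converges. This range contains the Coulomb interaction. The following result shows that collisions are then not negligible at infinity: they force the gas into local equilibrium. Let $\mathfrak M$ consist of the Maxwellians $ce^{-|v-v_0|^2/\vartheta}$, with $c\geq0$, $v_0\in\R^d$, and $\vartheta>0$, and set
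\[
\operatorname{dist}(g):=\inf_{\mu\in\mathfrak M}\|g-\mu\|_{L^1(\R^d)},\qquad\delta(t):=\intr\operatorname{dist}(f(t,x,\cdot))\,dx .
\]

\begin{proposition}\label{prop_soft}
Consider the Boltzmann equation under {\bf (H1)} and {\bf (H2)} with $-d<\gamma\leq1-d$, or the Landau equation with $d=3$ and $-3\leq\gamma\leq-2$. If $f\geq0$ satisfies \eqref{ini} and \eqref{apriori}, then
\[
\int_{\{t\geq1:\ \delta(t)>\e\}}\frac{dt}{t^{d+\gamma}}<\infty\qquad\mbox{for every }\e>0 .
\]
In particular, $\delta(t)\leq\e$ outside a set of times of finite logarithmic measure.
\end{proposition}
\begin{proof}
We claim that for all $A\geq1$ and $\e'>0$ there is $C$ such that
\[
\operatorname{dist}(g)\leq\e'+CD(g)\qquad\mbox{for all }g\in\mk_A .
\]
Otherwise, since $\operatorname{dist}\leq A$ on $\mk_A$, there are $g_n\in\mk_A$ with $\operatorname{dist}(g_n)>\e'$ and $D(g_n)\to0$. By Lemma \ref{lem_advw} or Lemma \ref{lem_des} and the moment bound, a subsequence converges to some $g$ in $L^1$ and almost everywhere. Lower semicontinuity gives $D(g)=0$. By the equality case of the $H$-theorem (see \cite{Vil2}), $g\in\mathfrak M$, which is a contradiction.

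The bound \eqref{F_bd} and Lemma \ref{lem_good} do not use the sign of $\kappa$. Moreover, the change of variables \eqref{frame} gives $\delta(t)=\intr\operatorname{dist}(F(\tau,y,\cdot))\,dy$. We apply Lemma \ref{lem_good} with $\e/4$, and then the claim with $\e'=\e/(4|B_r|)$, to obtain
\[
\delta(t)\leq\frac\e2+C_\e\,\md_F(\tau).
\]
Thus $\md_F(\tau)\geq\e/(2C_\e)$ whenever $\delta(t)>\e$. Since $t^{-d-\gamma}dt=|\tau|^{\kappa-1}d\tau$, the conclusion follows from \eqref{F_bd}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{A velocity averaging inequality}

The following lemma is a variant of the averaging lemmas of \cite{GLPS,DLM}. We give the proof because we need a constant which does not depend on $\ell$ and $T$. The operators $U$, $M_\ell$, and $S_\lambda$ are those of Section \ref{sec_pf}.

\begin{lemma}\label{lem_avg}
Let $0<\ell\leq1$ and $T>0$. Let $u$ be measurable on $[-3T,-T]\times\R^d\times\R^d$, with $\|u(\tau)\|_1+\|u(\tau)\|_\infty\leq K$. Suppose that \eqref{two_sided} holds for all $\tau_1<\tau_2$ in a subset of $[-3T,-T]$ of full measure, with a nondecreasing function $\Theta_\ell$ of oscillation at most one. Then, for all $\Lambda\geq1$,
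\[
\frac1T\int_{-2T}^{-T}|\la u,M_\ell u-S_\Lambda M_\ell u\ra|\,d\tau\leq C\Lambda^{-1/8},
\]
where $C$ depends only on $d$, $K$, and the fixed functions $\phi$ and $\zeta$.
\end{lemma}
\begin{proof}
Let $P_\lambda:=S_{2\lambda}-S_\lambda$. Its symbol is bounded by one and supported in $|\xi|\geq\lambda/(\ell T)$. For each $\tau$,
\begin{equation}\label{LP}
M_\ell u-S_\Lambda M_\ell u=\sum_{\lambda=2^k\Lambda,\ k\geq0}P_\lambda M_\ell u\qquad\mbox{in }L^2 .
\end{equation}
Fix $\lambda\geq1$ and set $h_0:=T\lambda^{-3/4}\leq T$. For $-2T\leq\tau\leq-T$, we split $P_\lambda M_\ell u(\tau)=a_\lambda(\tau)+b_\lambda(\tau)$, where
\begin{align*}
a_\lambda(\tau)&:=\frac1{h_0}\int_0^{h_0}P_\lambda M_\ell\,U(h)u(\tau-h)\,dh,\\
b_\lambda(\tau)&:=\frac1{h_0}\int_0^{h_0}P_\lambda M_\ell\big(u(\tau)-U(h)u(\tau-h)\big)\,dh .
\end{align*}

\noindent(i) {\it Estimate of $b_\lambda$.} Let $\|\psi\|_\infty\leq1$ and $\varphi:=P_\lambda M_\ell\psi$. The kernels of $P_\lambda$ and $M_\ell$ are real and even, so
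\[
\big\la P_\lambda M_\ell\big(u(\tau)-U(h)u(\tau-h)\big),\psi\big\ra=\la u(\tau),\varphi\ra-\la u(\tau-h),U(-h)\varphi\ra .
\]
By \eqref{test_bd}, $[U(-h)\varphi]_\ell\leq C\lambda^{1/2}$ for $0\leq h\leq h_0$. Hence \eqref{two_sided} gives, for almost every $\tau$,
\[
\|b_\lambda(\tau)\|_1\leq\frac{C\lambda^{1/2}}{h_0}\int_0^{h_0}\big(\Theta_\ell(\tau)-\Theta_\ell(\tau-h)\big)\,dh .
\]
Since the oscillation of $\Theta_\ell$ is at most one, $\int_{-2T}^{-T}(\Theta_\ell(\tau)-\Theta_\ell(\tau-h))\,d\tau\leq h$. It follows that
\begin{equation}\label{b_est}
\frac1T\int_{-2T}^{-T}\|b_\lambda\|_1\,d\tau\leq C\lambda^{1/2}\,\frac{h_0}T=C\lambda^{-1/4}.
\end{equation}

\noindent(ii) {\it Estimate of $a_\lambda$.} We extend $u$ by zero outside $[-3T,-T]$, so that $a_\lambda$ is defined for all $\tau\in\R$. Taking the Fourier transform in $(\tau,y)$, with dual variables $(\omega,\xi)$, we get
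\[
|\hat a_\lambda(\omega,\xi,w)|\leq\mathbf 1_{\{|\xi|\geq\lambda/(\ell T)\}}\intr\phi_\ell(w-\tilde w)\,\big|k\big(h_0(\omega+\tilde w\cdot\xi)\big)\big|\,|\hat u(\omega,\xi,\tilde w)|\,d\tilde w,
\]
where $k(r):=(1-e^{-ir})/(ir)$ belongs to $L^2(\R)$. Integrating first in the direction of $\xi$, we find for $|\xi|\geq\lambda/(\ell T)$ that
\[
\intr\phi_\ell(w-\tilde w)\,\big|k\big(h_0(\omega+\tilde w\cdot\xi)\big)\big|^2\,d\tilde w\leq\frac{C}{\ell h_0|\xi|}\leq C\lambda^{-1/4}.
\]
The Cauchy-Schwarz inequality now gives $|\hat a_\lambda|^2\leq C\lambda^{-1/4}M_\ell(|\hat u|^2)$. By Plancherel's theorem,
\begin{equation}\label{a_est}
\frac1T\int_{-2T}^{-T}\|a_\lambda\|_2^2\,d\tau\leq\frac{C\lambda^{-1/4}}T\int_{-3T}^{-T}\|u\|_2^2\,d\tau\leq C\lambda^{-1/4}.
\end{equation}

Finally, $|\la u,P_\lambda M_\ell u\ra|\leq\|u\|_2\|a_\lambda\|_2+\|u\|_\infty\|b_\lambda\|_1$. By \eqref{b_est} and \eqref{a_est}, the mean of this quantity over $[-2T,-T]$ is at most $C\lambda^{-1/8}$. Summing over $\lambda$ in \eqref{LP} completes the proof.
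\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
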